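\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\lie}{\mathcal L}
\newcommand{\sol}{\mathfrak A}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Complete Riemannian metrics with projective vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lie's problem asks for the metrics that admit a projective vector field. Its classical solutions are local and hold near generic points. We solve the Riemannian problem in the large: in every dimension $n\ge2$ we list all complete, simply connected Riemannian manifolds with a non-affine projective vector field, which need not be complete. For $n\geq3$ we also give local normal forms near every point, including zeros of the field and points where eigenvalues of the Benenti tensor collide.
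\end{abstract}
\maketitle

\section{Introduction}

\subsection{Basic definitions and the problem}

Throughout, $(M,g)$ is a connected $C^\infty$ Riemannian manifold of dimension $n\ge2$.

\begin{definition}
A vector field $v$ is \emph{projective} if its local flow maps geodesics to reparametrised geodesics. It is \emph{affine} if $\lie_v\nabla=0$, and \emph{homothetic} if $\lie_vg=cg$ with $c\in\R$ (\emph{properly} so if $c\neq0$).
\end{definition}

Affine fields are understood through the de Rham decomposition \cite[Ch.~VI]{KN}. The substance of the problem raised by Lie \cite{Lie} is therefore to find the metrics with a \emph{non-affine} projective vector field. We ask which of them are complete, and what they look like near an arbitrary point.

\subsection{State of the art}

For surfaces, Lie's problem was solved near generic points in \cite{BMM,M12,MV20}. Manno, Matveev and Salis \cite{MMS} have recently treated the remaining points for surfaces with at least two projective fields. For $n\ge3$, Solodovnikov \cite{Sol} reduced the Riemannian problem at generic points to ordinary differential equations; see \cite{Am} for later work, also in other signatures. Manno and Vollmer \cite[Theorem~1]{MV22} gave an explicit local list in dimension three. It concerns non-vanishing fields and rests on Levi-Civita coordinates, which exist near almost every point.

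Less is known at the other points. Collisions of eigenvalues are studied, without a vector field, in \cite{Mbif}, and non-linearisable zeros of projective fields in \cite{Ma}.

The main global result is Matveev's proof of the Lichnerowicz--Obata conjecture \cite{M07}: a complete Riemannian manifold with a \emph{complete} non-affine projective field has constant positive curvature. See \cite{KM,BMR} for indefinite metrics. Unlike affine fields, projective fields on complete manifolds can be incomplete. Euclidean space, hyperbolic space and certain warped products (cf.\ \cite{Ta}) are classical examples. We know of no earlier classification that allows incomplete fields.

\subsection{The results}

We write $g_{S^k}$ for the metric of the unit sphere, and $y\pa_y$ for the Euler field of a vector variable $y$. Terms belonging to zero-dimensional factors are to be omitted.

\begin{theorem}\label{thm:global}
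A complete, simply connected Riemannian manifold of dimension $n\ge2$ admits a non-affine projective vector field if and only if, up to a constant factor, it is isometric to one of the following. Here $(N,h)$ is any complete, simply connected Riemannian manifold, $A>0$ is a constant, and $v$ is such a field. In \textup{(5)--(8)}, $z$ ranges over a Euclidean space.
\begin{enumerate}
\item Euclidean space or the round sphere.
\item $g=dt^2+e^{2t}h$ on $\R\times N$, with $v=e^{2t}\pa_t$.
\item $g=dt^2+\sinh^2t\,g_{S^{d-1}}+\cosh^2t\;h$ on $\mathbb H^d\times N$, $d\ge1$, with $v=\sinh 2t\,\pa_t$.
\item $g=(x^{-2}+y^{-2})(dx^2+A\,dy^2)+(xy)^{-2}h$ on $\{x,y>0\}\times N$, with $v=x^{-1}\pa_x-y^{-1}\pa_y$.
\item $g=e^xx^{-2}dx^2+x^{-1}|dz|^2$ on $x>0$, with $v=2\pa_x+z\pa_z$.
\item For real $\alpha\ge2$, on $0<q<1$, $y\in\R^d$, $d\ge0$,
\[
g=\frac{dq^2}{q^\alpha(1-q)^2}+\frac{q|dy|^2+|dz|^2}{1-q},\qquad v=2q\pa_q+(1-\alpha)(y\pa_y+z\pa_z).
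\]
\item For even $k\ge4$, on $-1<x<1$,
\[
g=\frac{dx^2}{(1-x^k)^2}+\frac{|dz|^2}{1-x^k},\qquad v=2x\pa_x+(2-k)z\pa_z .
\]
\item On $q>1$, $y\in\R^d$, $Q(y)<\Id$,
\[
g=\frac{1}{(q-1)\det(1-Q)}\Big(\big\langle (q-Q)(1-Q)^{-1}dy,dy\big\rangle+\frac{A\,\omega\,dq^2}{q(q-1)}+|dz|^2\Big),
\]
with $v=kq\pa_q+y\pa_y+z\pa_z$, where $(Q,\omega,k)$ is either
\[
\big(yy^T,\ q-|y|^2,\ 2\big),\ d\ge1,\quad\text{or}\quad\big(e_1y^T+ye_1^T,\ (q-y_1)^2-|y|^2,\ 1\big),\ d\ge2 .
\]
\end{enumerate}
For $n=2$ there are in addition the following surfaces.
\begin{enumerate}\setcounter{enumi}{8}
\item On the square $|x|,|y|<1$, with $v=x\pa_x-y\pa_y$,
\[
g=\frac{1-x^4y^4}{(1-x^4)(1-y^4)}\Big(\frac{dx^2}{1-x^4}+\frac{A\,dy^2}{1-y^4}\Big).
\]
\item $g=f^{-2}dr^2+f^{-1}r^2d\theta^2$ on the unit disc, where $f=(1-r^2)(1-ar^2)$ and $0\ne a\le1$, with $v=x\pa_x-y\pa_y$ in Cartesian coordinates.
\item $g=\big(a^2x^{-2}+b^2y^{-2}+(a+b)^2z^{-2}\big)g_{S^2}$ on the octant $\{x,y,z>0\}\subset S^2$, where $a,b>0$.
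\item $g=\big(a^2x^{-2}+b^2y^{-2}-(a-b)^2\big)g_{S^2}$ on the lune $\{x,y>0\}\subset S^2$, where $a>b>0$.
\item $g=\big((x+x^{-1})^2+y^2\big)(dx^2+dy^2)$ on the half-plane $x>0$.
\end{enumerate}
\end{theorem}

The fields for (11)--(13) are given in Section~\ref{sec:surf}. The families overlap for special parameters; for instance, hyperbolic space occurs several times. For an arbitrary complete manifold the theorem describes the universal cover. We also obtain a Lichnerowicz--Obata theorem in which finite volume replaces the completeness of the field.

\begin{corollary}\label{cor:vol}
A complete Riemannian manifold of finite volume and dimension $n\ge3$ with a non-affine projective vector field has constant positive curvature.
\end{corollary}

The local result needs some notation. Fix $\delta\in\{1,0,-1\}$ and $\kappa\in\R$, put $P(t)=t^2-\delta$, and let $\Phi(t)$ be, respectively,
\[
|t-1|^{(n+1-\kappa)/2}|t+1|^{(n+1+\kappa)/2},\qquad |t|^{n+1}e^{\kappa/t},\qquad (1+t^2)^{(n+1)/2}e^{-\kappa\arctan t}.
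\]
Thus $P\Phi'=((n+1)t-\kappa)\Phi$ where $P\ne0$.

\begin{definition}\label{def:block}
A \emph{block} of dimension $d$ and value $\rho$ is a germ $(N,h,L,u)$ of a $d$-dimensional Riemannian manifold with a $(1,1)$-tensor and a vector field, of one of the following types. Here $A>0$ and $c=\kappa+(2d+1-n)\rho$.
\begin{itemize}
\item[(R)] $d=1$, $P(\rho)\ne0$, and $h=A\,d\lambda^2/\Phi(\lambda)$, $L=\lambda$, $u=P(\lambda)\pa_\lambda$ near $\lambda=\rho$.
\item[(C)] $P(\rho)=0$, $L=\rho\Id$, and $h,u$ are arbitrary subject to $\lie_uh=ch$.
\item[(S)] $\delta=1$, $\rho=\pm1$, $c=4\rho/k$, and near $0\in\R^d$
\[
h=A\frac{\langle(1-Q)^{n-d-1}dy,dy\rangle}{\det(1-Q)},\qquad L=\rho(1+Q)(1-Q)^{-1},\qquad u(y)=\frac{2\rho}{k}y+\Theta y .
\]
The matrix $\Theta$ is constant and skew-symmetric, and one of the following holds:
\begin{itemize}
\item[(S1)] $d=1$, $k$ is a positive integer, $Q=\pm y^k$;
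\item[(S2)] $d\ge2$, $k=2$, $Q=\pm yy^T$;
\item[(S3)] $d\ge2$, $k=1$, $Q=e_1y^T+ye_1^T$, $\Theta e_1=0$.
\end{itemize}
\end{itemize}
Blocks with distinct values and total dimension $n$ are \emph{glued} by setting, on $\prod_jN_j$,
\begin{equation}\label{eq:glue}
g=\sum_jh_j\Big(\pm\prod_{i\ne j}\chi_i(L_j)\,\cdot\,,\,\cdot\Big),\qquad L=\bigoplus_jL_j,
\end{equation}
and $v=\sum_ju_j$. Here $\chi_i(t)=\det(t-L_i)$, and the signs make $g$ positive definite.
\end{definition}

\begin{theorem}\label{thm:local}
Let $n\ge3$ and let $g$ admit a non-affine projective vector field. Then near \emph{every} point of $M$ one of the following holds.
\begin{enumerate}
\item[(i)] $g$ is glued from blocks, not all of type \textup{(C)}.
\item[(ii)] $g=ds^2+dr^2+r^2h$, where $r>0$ and $h$ is an $(n-2)$-dimensional metric.
\end{enumerate}
Conversely, these metrics admit the non-affine projective fields $\sum_ju_j$ and $s(s\pa_s+r\pa_r)$, respectively.
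\end{theorem}

At generic points only (R) and (C) occur. This part of Theorem~\ref{thm:local} is essentially contained in \cite{Sol}, and for $n=3$ it is the situation of \cite{MV22}. The blocks (S) account for all other points, and the proof of Theorem~\ref{thm:global} depends on them. We do not treat indefinite metrics.

\subsection{Structure and strategy}

Section~\ref{sec:prelim} collects known tools. Section~\ref{sec:action} reduces the problem, for $n\ge3$, to fields whose Benenti tensor obeys a Riccati equation. The use of this equation together with the splitting construction goes back to \cite{Sol,BM,BMR,MV22}. In Section~\ref{sec:local} we classify the blocks; the key is that a singular block carries an auxiliary metric for which the field is a proper homothety with a zero. In Section~\ref{sec:complete} we show that completeness allows at most three non-constant eigenvalues and imposes arithmetic conditions on two exponents. Section~\ref{sec:surf} deals with surfaces, and only there do we use earlier local classifications. Section~\ref{sec:proofs} assembles the proofs.

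We write $gT$ for $g(T\cdot,\cdot)$ and identify scalars with multiples of $\Id$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Benenti tensors and the degree of mobility}

A self-adjoint $(1,1)$-tensor $L$ is \emph{compatible} with $g$, or a \emph{Benenti tensor}, if
\begin{equation}\label{eq:sin}
\nabla_XL=X\otimes\Lambda^\flat+\Lambda\otimes X^\flat,\qquad \Lambda=\tfrac12\grad\tr L .
\end{equation}
The dimension of the space $\sol$ of these tensors is the \emph{degree of mobility}. The following facts are standard \cite{Sin,EM,BM}.

With $\mu=\frac1n\operatorname{div}\Lambda$, the triple $(L,\Lambda,\mu)$ satisfies a closed linear first-order system, in which $\nabla\Lambda-\mu\Id$ is pointwise linear in $L$. In particular, an element of $\sol$ that vanishes on an open set is zero.

If $L\in\sol$ is positive definite, then $L$ is compatible with $gL$, and $L^{-1}$ is compatible with $gL^{-1}/\det L$.

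A field $v$ is projective if and only if $\lie_vg=g(L+\tr L)$ with $L\in\sol$. In that case
\begin{equation}\label{eq:lie}
(\lie_v\nabla)(X,Y)=g(\Lambda,X)Y+g(\Lambda,Y)X,\qquad \lie_v\Ric=(1-n)\nabla\Lambda^\flat,\qquad \lie_vL-L^2\in\sol .
\end{equation}
So $v$ is affine exactly when $\tr L$ is constant. The last relation expresses the projective invariance of \eqref{eq:sin} as an equation for $L\sigma$, where $\sigma=(\det g)^{1/(n+1)}g^{-1}$ and $\lie_v\sigma=-L\sigma$.

\begin{proposition}[\cite{KM}; see also {\cite[\S2.2]{FM}}]\label{prop:KM}
If $n\ge3$ and $\dim\sol\ge3$, there is a constant $K$ such that every $L\in\sol$ satisfies, for some function $\mu$,
\begin{equation}\label{eq:ext}
\nabla\Lambda=\mu\Id-KL,\qquad d\mu=-2K\Lambda^\flat .
\end{equation}
\end{proposition}

\begin{proposition}[Splitting and gluing, \cite{BM}]\label{prop:split}
Let $L\in\sol$, let $p$ be any point, and let $\rho_j$ be the distinct eigenvalues of $L(p)$. A neighbourhood of $p=(p_j)$ is a product $\prod_jN_j$ on which \eqref{eq:glue} holds, where $h_j,L_j$ are compatible on $N_j$ and $L_j(p_j)=\rho_j\Id$. Conversely, \eqref{eq:glue} turns compatible pairs with disjoint spectra into a compatible pair.
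\end{proposition}

The next lemma is known in substance \cite{M07,Mbif}. We include a short proof.

\begin{lemma}\label{la:geo}
Let $L$ be compatible with a Riemannian metric in dimension at least two, and let $\nu_1\le\nu_2\le\cdots$ be its eigenvalues.
\begin{enumerate}
\item[(a)] If $x,y$ are joined by a geodesic, then $\nu_i(x)\le\nu_{i+1}(y)$.
\item[(b)] If $L$ is scalar at three points of a convex ball, it is a constant scalar.
\item[(c)] If $L(p)=0$ and $L\not\equiv0$, then in normal coordinates at $p$ either $L=ey^T+ye^T+O(|y|^2)$ with $e\ne0$, or $L=\mu_0\,yy^T+O(|y|^3)$ with $\mu_0\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:sin}, the restriction of $gL$ to $\dot\gamma^\perp$ is parallel along any geodesic $\gamma$. Cauchy's interlacing theorem gives (a). In (b) the three scalars agree by (a), and we may take them to be $0$. At a generic point of the ball, $gL$ then vanishes on three distinct hyperplanes, so it is zero. In (c) put $e=\Lambda(p)$. If $e=0$, the closed system gives $\nabla\Lambda(p)=\mu_0\Id$ with $\mu_0\ne0$. Now integrate \eqref{eq:sin} along radial geodesics.
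\end{proof}

\subsection{Facts from Riemannian geometry}

We use three classical results.

\begin{itemize}
\item[(F1)] A metric is flat near a zero of a properly homothetic field. A complete manifold with such a field is Euclidean space \cite[VI.2--3]{KN}.
\item[(F2)] Let $X,M$ be connected analytic Riemannian manifolds, with $M$ complete. A germ of an isometry from $X$ to $M$ continues along every path in $X$. If both are complete and simply connected, it extends to an isometry $X\to M$ \cite[VI.6]{KN}.
\item[(F3)] If a complete, simply connected manifold is locally a warped product with respect to a global pair of orthogonal foliations, it is globally the warped product of two leaves. These are complete and simply connected \cite{Hi}.
\end{itemize}

\section{The action of a projective vector field on $\sol$}\label{sec:action}

\begin{definition}
A \emph{Riccati field} is a vector field $v$ such that, for some $L\in\sol$, $\delta\in\{0,\pm1\}$ and $\kappa\in\R$,
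\begin{equation}\label{eq:ric}
\lie_vg=g(L+\tr L+\kappa),\qquad \lie_vL=P(L)=L^2-\delta .
\end{equation}
\end{definition}

Riccati fields are projective. Conversely, suppose $\lie_vL-L^2$ in \eqref{eq:lie} is a linear combination of $\Id$ and $L$. Then we reach \eqref{eq:ric} by adding a constant to $L$ and rescaling $v$ and $L$. In particular, \emph{if $\dim\sol=2$, every non-affine projective field is a multiple of a Riccati field}.

For larger $\sol$ we pass to another field. We use the known correspondence between solutions of \eqref{eq:ext} and parallel tensors on the cone over $M$ (see \cite{FM}).

\begin{proposition}\label{prop:red}
Let $n\ge3$ and let $M$ carry a non-affine projective field $v$. Then either $M$ carries a non-affine Riccati field, or it carries a parallel unit field and a field $E$ with $\nabla E=\Id$.
\end{proposition}
\begin{proof}
Write $\lie_vg=g(L+\tr L)$, so that $\Lambda\not\equiv0$. We may assume $\dim\sol\ge3$ and, rescaling $g$, that \eqref{eq:ext} holds with $K\in\{0,\pm1\}$.

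Let $K=0$. Then $\mu$ is constant and $\nabla\Lambda=\mu\Id$, so $\Ric(\Lambda,\cdot)=0$. Hence $(\lie_v\Ric)(\Lambda,\Lambda)=0$, and \eqref{eq:lie} gives $\mu=0$. Thus $\Lambda$ is parallel. By \eqref{eq:sin}, the field $E=|\Lambda|^{-2}(L-\frac12\tr L)\Lambda$ satisfies $\nabla E=\Id$.

Let $K=\pm1$. On the orthogonal sum $TM\oplus\R e$ with $\langle e,e\rangle=K$, consider the metric connection
\[
D_XY=\nabla_XY-Kg(X,Y)e,\qquad D_Xe=X .
\]
Every self-adjoint endomorphism of this bundle can be written as
\[
TX=LX-g(\Lambda,X)e,\qquad Te=-K\Lambda+K\mu e,
\]
and $DT=0$ is equivalent to \eqref{eq:sin} and \eqref{eq:ext}. So there is a parallel non-scalar $T$.

Some non-scalar polynomial in $T$ has square $\delta\in\{0,1\}$. If the minimal polynomial has two coprime factors, take the difference of the two projectors. Otherwise $T$ has a single eigenvalue $\tau$, which is real because the bundle has rank at least $4$ and index at most $1$. Then take the last non-zero power of $T-\tau$.

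Let $(L,\Lambda,\mu)$ now belong to this polynomial. Then $L^2+K\Lambda\otimes\Lambda^\flat=\delta$. Moreover $\Lambda\not\equiv0$, since otherwise \eqref{eq:ext} would make the endomorphism scalar. For $w=-\frac K2\Lambda$ we find
\[
\lie_wg=g(L-K\mu),\qquad \lie_wL=\nabla_wL+[L,\nabla w]=-K\Lambda\otimes\Lambda^\flat=L^2-\delta .
\]
Since $\tr L+K\mu$ is constant, $w$ is a non-affine Riccati field.
\end{proof}

\section{Riccati fields near an arbitrary point}\label{sec:local}

\begin{lemma}\label{la:split}
In the splitting of Proposition~\ref{prop:split}, \eqref{eq:ric} holds if and only if $v=\sum_ju_j$, where $u_j$ is a field on $N_j$ and, with $d_j=\dim N_j$,
\begin{equation}\label{eq:block}
\lie_{u_j}L_j=P(L_j),\qquad \lie_{u_j}h_j=h_j\big((d_j+1-n)L_j+\tr L_j+\kappa\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\pi$ be the projector onto $TN_j$, and assume $\lie_vL=P(L)$. Differentiating $[\pi,L]=0$ shows that $\lie_v\pi$ commutes with $L$, hence with $\pi$. Differentiating $\pi^2=\pi$ then gives $\lie_v\pi=0$. So $v$ splits, and $\lie_vL=P(L)$ amounts to the first equation in \eqref{eq:block}. That equation implies
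\[
(u_i+P(t)\pa_t)\log|\chi_i(t)|=\tr\big((t-L_i)^{-1}(t^2-L_i^2)\big)=d_it+\tr L_i .
\]
Thus $\lie_v(\chi_i(L_j))=\chi_i(L_j)(d_iL_j+\tr L_i)$. Substituting this in \eqref{eq:glue} shows that the remaining two equations are equivalent.
\end{proof}

\begin{proposition}\label{prop:local}
Let $n\geq2$. Near every point, a solution $(g,L,v)$ of \eqref{eq:ric} is glued from blocks. Conversely, every gluing of blocks solves \eqref{eq:ric}.
\end{proposition}
\begin{proof}
We examine one factor $(N,h,L,u)$ of Lemma~\ref{la:split}, of dimension $d$, with $L(p)=\rho\Id$.

\emph{Step 1: the regular factors.} If $L\equiv\rho$ near $p$, then \eqref{eq:block} says precisely that the factor has type (C). If $d=1$ and $P(\rho)\ne0$, then $\lambda=L$ is a coordinate and $u=P(\lambda)\pa_\lambda$. For $h=d\lambda^2/\Psi$, the second equation in \eqref{eq:block} reads $P\Psi'=((n+1)\lambda-\kappa)\Psi$. This is type (R).

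In all other cases $u(p)=0$ and $P(\rho)=0$. Indeed, by the first equation in \eqref{eq:block}, $L$ is scalar along the orbit of $p$. If $d\ge2$, Lemma~\ref{la:geo}(b) forces $u(p)=0$, and the trace of that equation gives $P(\rho)=0$. If $d=1$ and $P(\rho)=0$, then $L=\rho$ along the orbit, which must therefore be a point. We consider these cases from now on.

Step 1 applies at every point. Hence any eigenvalue $\lambda$ with $P(\lambda)\ne0$ is simple, and
\begin{equation}\label{eq:W}
|\chi'(\lambda)|\,|d\lambda|^2=\Phi(\lambda)/A\qquad\text{with $A>0$ locally constant,}
\end{equation}
where $\chi$ is the characteristic polynomial. Here we use that, by \eqref{eq:glue}, the left side is the same whether it is computed on $M$ or on any factor containing $\lambda$.

\emph{Step 2: $\delta\ne0$.} Suppose $\delta=\rho=0$, so that $\Phi=|\lambda|^{n+1}e^{\kappa/\lambda}$. If $d=1$, choose an interval on which $\lambda\ne0$, with $\lambda=0$ at one end. As $d\lambda$ is bounded, \eqref{eq:W} forces $\kappa/\lambda\le0$ there. Then $|d\lambda|\le C|\lambda|$, and $\lambda$ cannot reach $0$.

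If $d\ge2$, we approach $p$ along a ray and use Lemma~\ref{la:geo}(c). By \eqref{eq:sin}, $|d\lambda|=2|h(\Lambda,\xi)|$ for a unit eigenvector $\xi$. In the first case of the lemma take the ray orthogonal to $e$. The eigenvalues are $\pm|e||y|$ and $0$, up to $O(|y|^2)$. For the largest one, $|d\lambda|\to\sqrt2|e|$, so the left side of \eqref{eq:W} is comparable to $|\lambda|^{d-1}$. In the second case the eigenvalue $\lambda\sim\mu_0|y|^2$ has $|d\lambda|\sim2|\mu_0||y|$, and the others are $O(|y|^3)$. The left side is then comparable to $|\lambda|^d$. Since $d\le n$, both cases contradict \eqref{eq:W}.

\emph{Step 3: the singular factors.} Now $\delta=1$ and $\rho=\pm1$. Put
\[
Q=(L-\rho)(L+\rho)^{-1},\qquad \tilde h=\det(1-Q)\,h(1-Q)^{d+1-n}.
\]
The first equation in \eqref{eq:block} gives $\lie_u(1-Q)=-(1-Q)(L-\rho)$. It follows that \eqref{eq:block} is equivalent to
\begin{equation}\label{eq:hom}
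\lie_uQ=2\rho Q,\qquad \lie_u\tilde h=c\tilde h,\qquad c=\kappa+(2d+1-n)\rho .
\end{equation}
In normal coordinates of $\tilde h$ at $p$, we thus have $u(y)=\frac c2y+\Theta y$ with $\Theta$ skew-symmetric. Along the flow of $\rho u$, the norm $|Q|=(\tr Q^2)^{1/2}$ is multiplied by $e^{2t}$, and $|y|$ by $e^{\rho ct/2}$. If $\rho c\le0$, forward orbits stay in a small ball, which forces $Q\equiv0$. So $\rho c>0$, and $\tilde h$ is flat by (F1).

With $k=4\rho/c$, the function $|Q|/|y|^k$ is constant on orbits. Hence $Q$ is $O(|y|^k)$ but not $o(|y|^k)$. By Taylor's theorem, $k$ is an integer and $Q$ has a leading term $Q_k$ of degree $k$. As $u$ is linear, $Q-Q_k$ solves the same equation as $Q$. It is $o(|y|^k)$, so it vanishes. For $d\ge2$, Lemma~\ref{la:geo}(c) determines $Q_k$. After rotating and rescaling $y$ we obtain (S1), (S2) or (S3). In the last case $\lie_uQ=2\rho Q$ means $\Theta e_1=0$.

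\emph{Step 4: the converse.} The computations above show that all blocks satisfy \eqref{eq:block}. Compatibility is trivial for (R) and (C). For (S), $1-Q$ is compatible with the Euclidean metric, hence with $\langle(1-Q)^{n-d}dy,dy\rangle$. Therefore $(1-Q)^{-1}$, and with it $L$, is compatible with $h$. Proposition~\ref{prop:split} and Lemma~\ref{la:split} finish the proof.
\end{proof}

\section{Complete metrics with a Riccati field}\label{sec:complete}

In this section $n\ge2$ and $v$ is a non-affine Riccati field on $M$.

\subsection{Eigenvalues as coordinates}

In each normal form, each ordered eigenvalue of $L$ is either a constant root of $P$ or nowhere locally constant. By connectedness the same alternative holds on $M$. Let $\lambda_1,\dots,\lambda_m$ be the non-constant eigenvalues; here $m\ge1$, as $v$ is not affine. Let $n_\rho\geq 0$ be the number of eigenvalues identically equal to the root $\rho$. We call $\rho$ \emph{attained} if some $\lambda_i$ equals $\rho$ somewhere, that is, if a block (S) of value $\rho$ occurs.

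On the open dense set $M^\circ$ where all $P(\lambda_i)\ne0$, formula \eqref{eq:glue} reads locally
\begin{equation}\label{eq:lam}
g=\sum_iA_i\frac{\prod_{j\ne i}|\lambda_i-\lambda_j|}{F(\lambda_i)}d\lambda_i^2+\sum_\rho\prod_j|\lambda_j-\rho|\;h_\rho,\qquad F(t)=\frac{\Phi(t)}{\prod_\rho|t-\rho|^{n_\rho}} .
\end{equation}
If $\delta=0$, then $F=|t|^{m+1}e^{\kappa/t}$, the root is not attained, and the block (C) has $c=\kappa$.

If $\delta=1$, choose a root $\rho$. Then
\[
F=|t-\rho|^\alpha|t+\rho|^\beta,\qquad \alpha+\beta=m+1 .
\]
We call $\alpha,\beta$ the \emph{exponents} of the roots. In the variable $q=(\lambda-\rho)/(\lambda+\rho)$ the roots become $0$ and $\infty$, and we label them accordingly. After absorbing powers of $2$ into $A_i$ and $h_{\pm\rho}$, we obtain
\begin{equation}\label{eq:q}
g=\frac1{\prod_j|1-q_j|}\Big(\sum_iA_i\frac{\prod_{j\ne i}|q_i-q_j|}{|1-q_i|\,|q_i|^\alpha}dq_i^2+\prod_j|q_j|\;h_0+h_\infty\Big),
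\end{equation}
\begin{equation}\label{eq:qv}
\frac v{2\rho}=\sum_iq_i\pa_{q_i}+u_0+u_\infty,\qquad \lie_{u_0}h_0=(1-\alpha)h_0,\quad \lie_{u_\infty}h_\infty=(\beta-1)h_\infty .
\end{equation}
Choosing the other root replaces $q$ by $1/q$ and exchanges $(\alpha,h_0)$ with $(\beta,h_\infty)$.

\begin{lemma}\label{la:const}
The $A_i$ are constant on $M$. If a block \textup{(S1)} occurs at $q=0$, then $n_0=0$ and $\alpha=2-2/k$. If a block \textup{(S2)} or \textup{(S3)} containing $q_i$ occurs at $q=0$, then $\alpha=1$, and $h_0=4A_ig_{S^{n_0}}$ nearby. The two non-constant eigenvalues of a block \textup{(S3)} have the same $A_i$.
\end{lemma}
\begin{proof}
The summand of \eqref{eq:glue} that belongs to a block (S) at $q=0$ is
\begin{equation}\label{eq:cart}
\frac{A'}{\prod_j|1-q_j|}\Big\langle{\prod_j}'|Q-q_j|\,(1-Q)^{-1}dy,dy\Big\rangle ,
\end{equation}
where $A'$ is a constant and the primed product runs over the $q_j$ outside the block. In terms of the non-constant eigenvalues of $Q$, the form $|dy|^2$ is, in the three cases,
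\[
\frac{dq^2}{k^2|q|^{2-2/k}},\qquad \frac{dq^2}{4|q|}+|q|g_{S^{d-1}},\qquad \frac{q_+-q_-}4\Big(\frac{dq_-^2}{|q_-|}+\frac{dq_+^2}{q_+}\Big)+|q_-q_+|g_{S^{d-2}},
\]
with $q_\pm=y_1\pm|y|$. Comparison with \eqref{eq:q} gives the statements about blocks. It also shows that every point of $M$ has a neighbourhood $U$ such that each $A_i$ is constant on $U\cap M^\circ$.
\end{proof}

\subsection{The ranges of the eigenvalues}

Assume now that $M$ is complete. On $\{P(\lambda_i)\neq0\}$ the field $\pa_i=\grad\lambda_i/|d\lambda_i|^2$ is smooth. Its flow translates $\lambda_i$ and fixes the other eigenvalues, and
\begin{equation}\label{eq:speed}
|\pa_i|^2=A_i\prod_{j\ne i}|\lambda_i-\lambda_j|\big/F(\lambda_i).
\end{equation}
Suppose $\lambda_i$ takes a value in a component $J$ of $\{P\ne0\}\subset\R$. By \eqref{eq:speed} and completeness, it then takes every value in $J$ along a trajectory of $\pa_i$. We say that $\lambda_i$ \emph{occupies} $J$. By Lemma~\ref{la:geo}(a), no two eigenvalues occupy the same interval. Hence $m\le3$. Moreover $\delta\ne-1$, since otherwise $n=m=1$.

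\begin{lemma}\label{la:range}
Let $\delta=1$, and let the root $\rho$, with exponent $\alpha$, be an endpoint of an occupied interval. Then one of the following holds.
\begin{enumerate}
\item[(a)] One side of $\rho$ is occupied. Either $\alpha\ge2$ and $\rho$ is not attained, or $\alpha=2-2/k$ with $k$ even and $\rho$ is attained in a block \textup{(S1)} or \textup{(S2)}.
\item[(b)] The two sides are occupied by different eigenvalues. Either $\alpha\ge3$ and $\rho$ is not attained, or $\alpha=1$ and $\rho$ is attained in a block \textup{(S3)}.
\item[(c)] One eigenvalue occupies both sides. Then $n_\rho=0$ and $\alpha=2-2/k$ with $k$ odd.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{la:const}, an attained root has $\alpha<2$.

Suppose $\lambda_i$ and $\lambda_j$, $i\neq j$, occupy the two sides. Using their flows, choose a point where they lie in the two adjacent intervals. By \eqref{eq:speed}, the trajectory of $(\rho-\lambda_i)\pa_i+(\rho-\lambda_j)\pa_j$ from this point has speed $O(e^{(\alpha-3)t/2})$. If $\alpha<3$, it converges to a point where $\lambda_i=\lambda_j=\rho$. The block there is (S3), so $\alpha=1$. This gives (b).

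Suppose only $\lambda_i$ is adjacent to $\rho$. If $\alpha\ge2$, it does not attain $\rho$ and so stays on one side. If $\alpha<2$, a trajectory of $\pa_i$ reaches $\lambda_i=\rho$ in finite length. The block at any such point is (S1) or (S2), and $\alpha$ determines $k$. For odd $k$ we obtain (c). For even $k$, the sign of $\lambda_i-\rho$ extends to a locally constant function on $M$, and we obtain (a).
\end{proof}

\subsection{The classification}

\begin{proposition}\label{prop:complete}
A complete, simply connected manifold with a non-affine Riccati field is, up to scale, a sphere or one of the manifolds \textup{(2)--(9)} of Theorem~\ref{thm:global}. Unless it is a sphere, some $\lambda_i$ is unbounded. Conversely, the metrics \textup{(2)--(9)} are complete, and the displayed fields are projective and non-affine.
\end{proposition}
\begin{proof}
\emph{Step 1: roots that are not attained.} Such a root, if $n_\rho>0$, gives a block (C) at every point. By \eqref{eq:glue} and (F3), applied once or twice, $M$ is a warped product of a complete, simply connected base $M_0$ with complete, simply connected fibres $(N_\rho,h_\rho)$. The squared warping functions are $\prod_j|\lambda_j-\rho|$. By Lemma~\ref{la:split}, $v$ induces a homothetic field on each fibre. By (F1), the fibre is Euclidean unless $\kappa=0$ (for $\delta=0$) or its exponent is $1$ (for $\delta=1$).

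\emph{Step 2: the parameters.} We identify the metric of $M_0$ and the warping functions on some open set.

Let $\delta=0$. The root is not attained, so \eqref{eq:speed} forces $\kappa/\lambda_i\le0$. If $m=2$, then $\kappa=0$, and $\lambda_1=-x^{-2}$, $\lambda_2=y^{-2}$ turns \eqref{eq:lam} into item (4). If $m=1$, rescale $v$ so that $\lambda_1>0$ and $\kappa\in\{0,-1\}$. We get item (2) with $\lambda_1=e^{2t}$, or item (5) with $\lambda_1=1/x$.

Let $\delta=1$. In the variable $q$ the three intervals are $J_-=(-\infty,0)$, $J_0=(0,1)$ and $J_+=(1,\infty)$. Only $J_-$ is bounded in the variable $\lambda$.

Suppose first that case (c) of Lemma~\ref{la:range} occurs, say at $q=0$. Then $m\le2$ and $\beta=m-1+2/k$ with $k$ odd. If $m=1$, the lemma requires $\beta\ge2$ or $\beta=2-2/k'$ with $k'$ a positive integer; the latter would give $k=k'=2$. If $m=2$, it requires $\beta=1$ or $\beta\ge3$. In both cases $k=1$. So $F=|t+\rho|^{m+1}$ and $n_\rho=0$. In the variables $\lambda_i+\rho$, formula \eqref{eq:lam} is that of the case $\delta=\kappa=0$, and we get item (2) or (4).

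Otherwise each $q_i$ occupies exactly one interval, and each endpoint $0$ or $\infty$ of an occupied interval has exponent at least $1$. We use the symmetry $q\mapsto1/q$ and Lemma~\ref{la:const} freely.

\smallskip\noindent$\bullet$ \emph{$m=1$, interval $J_-$.} Then $\alpha=\beta=1$, and $q=-\tan^2t$ gives the sphere
\[
4A_1(dt^2+\sin^2t\,g_{S^{n_0}}+\cos^2t\,g_{S^{n_\infty}}).
\]

\noindent$\bullet$ \emph{$m=1$, interval $J_0$.} The root $\infty$ is not attained, and $\beta=2-\alpha$. For $\alpha\ge2$ we get item (6). For $k=2$, $q=\tanh^2t$ gives item (3). For even $k\ge4$, $q=x^k$ gives item (7).

\smallskip\noindent$\bullet$ \emph{$m=2$.} Both roots are endpoints of occupied intervals, so $\alpha,\beta\ge1$ and $\alpha+\beta=3$. If both exponents lie in $(1,2)$, both roots fall under case (a), with even $k,k'\geq4$ and $2/k+2/k'=1$. Hence $k=k'=4$, $n=2$, and the intervals are $J_0,J_+$. Then $q_1=x^4$, $q_2=y^{-4}$ gives item (9).

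If not, we may assume $(\alpha,\beta)=(1,2)$. Then only one side of $\infty$ is occupied, and $h_\infty$ is Euclidean. If the intervals are $J_0,J_+$, then \eqref{eq:q} and \eqref{eq:cart} give item (8) with $Q=yy^T$. If they are $J_-,J_0$, there is a block (S3). Put $y=(y_1,y')$ and $w=\det(1-Q)=1-2y_1-|y'|^2$. Up to scale, \eqref{eq:cart} then gives
\[
g=\frac{dw^2}{4w^2}+\frac{|dy'|^2+|dz|^2}{w}.
\]
This is hyperbolic space, which belongs to item (2).

\smallskip\noindent$\bullet$ \emph{$m=3$.} Both roots fall under case (b), and $\alpha+\beta=4$. So we may assume $(\alpha,\beta)=(1,3)$, and we get item (8) with $Q=e_1y^T+ye_1^T$.

\smallskip
\emph{Step 3: globalisation.} We claim that $M_0$ and the warping functions are analytic. The blocks (R) and (S) are analytic. Any other block of $M_0$ is a block (C) whose value $\rho$ is attained elsewhere. By Step 2, case (c) does not occur then. Thus the trajectories in the proof of Lemma~\ref{la:range} lead from every point of $M^\circ$, within $M^\circ$, to a block (S) of value $\rho$. By \eqref{eq:lam} the corresponding flows preserve $h_\rho$. So $h_\rho$ is locally a round metric on a dense set, hence everywhere, and the claim follows.

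The bases of the models in Step 2 are analytic and simply connected, and they are complete by Step 4. By (F2) the local isometry of bases extends to a global one. It matches the warping functions by analyticity.

\emph{Step 4: the converse.} On a dense open set, the metrics (2)--(9) have the form \eqref{eq:lam} or \eqref{eq:q}. The displayed fields are multiples of the corresponding glued fields, see \eqref{eq:qv}. By Proposition~\ref{prop:local} and continuity they are projective, and they are non-affine because $m\geq1$.

A warped product of complete manifolds is complete, so only the bases need checking. This is immediate for (2), (3), (5), (6) and (7). For (4) and (9), use the lower bounds
\[
\frac{dx^2}{x^2}+A\frac{dy^2}{y^2}\qquad\text{and}\qquad \frac{dx^2}{(1-x^4)^2}+A\frac{dy^2}{(1-y^4)^2}.
\]
For (8), use \eqref{eq:q} with $\alpha=1$ and either $0\le q_1<1<q_2$ or $q_1\le0\le q_2<1<q_3$. In both cases
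\[
\prod_{j\ne i}\frac{|q_i-q_j|}{|1-q_j|}\ge|q_i|\qquad\text{for all }i,
\]
since one factor is at least $|q_i|$ and any other is at least $1$. So the functions $\log|1-q_i|$ are Lipschitz. Together they map the base properly to $\R^m$, and therefore the base is complete.
\end{proof}

\section{Complete surfaces with degree of mobility at least three}\label{sec:surf}

Proposition~\ref{prop:KM} fails for $n=2$. We replace it by the local classification at generic points, combined with analyticity.

\subsection{Analyticity}

\begin{lemma}\label{la:an}
A Riemannian surface with $\dim\sol\ge3$ is analytic.
\end{lemma}
\begin{proof}
Write $g=\phi|dz|^2$ near a point $z=0$. For $L\in\sol$, the tensor $(\tr L-L)g^{-1}$ is a quadratic integral of the geodesic flow. Let $a\,\pa_z^2$ be its $(2,0)$-part. As is classical, the vanishing of the Poisson bracket implies that $a$ is holomorphic and that
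\begin{equation}\label{eq:dar}
\operatorname{Im}(2a\phi_{zz}+3a'\phi_z+a''\phi)=0 .
\end{equation}
By Lemma~\ref{la:geo}(b) we have two such functions $a_1,a_2$ that are independent over $\R$. By Lemma~\ref{la:geo}(c), $a_1$ vanishes at $0$ to order $j\le2$, with real leading coefficient if $j=2$. Using the normal forms of the quadratic differential $dz^2/a_1$ and a real rescaling, we may assume $a_1=z^j$.

Let $w=x+iy$ be $z$, $\sqrt z$ or $\log z$ for $j=0,1,2$, respectively. In this coordinate $a_1$ is a real constant, so by \eqref{eq:dar} the conformal factor is $X(x)+Y(y)$. Let $b\not\equiv0$ be the imaginary part of $a_2$ in this coordinate. Then \eqref{eq:dar} for $a_2$ becomes
\begin{equation}\label{eq:fuchs}
b(X''-Y'')+3(b_xX'-b_yY')+2b_{xx}(X+Y)=0 .
\end{equation}
For fixed generic $y$, this is a linear ODE for $X$ with analytic coefficients and at worst regular singular points. Smooth solutions of such an equation are analytic: formal solutions converge, and flat solutions of the homogeneous equation vanish. The same applies to $Y$, because $b_{xx}=-b_{yy}$. This settles $j=0$.

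For $j=1$, the factor $4|w|^2\phi(w^2)=X+Y$ is smooth at $w=0$. The same argument, on lines that avoid $0$, shows it to be analytic there. Hence $\phi$ equals its Taylor series.

For $j=2$, put $r=|z|$. Letting $r\to0$ in $r^2\phi=X+Y$ shows that $Y$ is constant. So $\phi$ is a smooth even function of $r$. Now $\pa_x=r\pa_r$, and $b$ is meromorphic in $r$. Thus \eqref{eq:fuchs} has a regular singularity at $r=0$, and $\phi$ is analytic in $r^2$.
\end{proof}

\subsection{The local classification at generic points}

\begin{proposition}[\cite{BMM,M12,MV20}]\label{prop:known}
Let a Riemannian surface with $\dim\sol\ge3$ carry a non-homothetic projective field. Then on some open set, up to a constant factor, one of the following holds.
\begin{enumerate}
\item[(a)] The curvature is constant.
\item[(b)] The projective fields are spanned by $\pa_y$ and $\pa_x+y\pa_y$, and, with $b\neq0$ and $\varepsilon=\pm1$,
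\[
g=\frac{e^{(b+2)x}dx^2}{(e^{bx}+\varepsilon)^2}+\frac{e^{bx}dy^2}{|e^{bx}+\varepsilon|}\qquad\text{or}\qquad g=\frac{e^{2x}dx^2}{x^2}+\frac{dy^2}{|x|}.
\]
\item[(c)] $g=w\,dw^2/R(w)^2+w\,dy^2/|R(w)|$, where $w>0$ and $R$ is a polynomial of degree at most two with $R(0)\ne0$.
\item[(d)] $g=a/(\det a)^2$, where, with $\tau=x+y^2$ and constants $K_i$,
\[
\tau^{1/3}a=K_1\,dx\,dy+K_2(\tau\,dy^2-2y\,dx\,dy)+K_3\big(9\tau\,dx^2-4y(9x+y^2)\,dx\,dy+12x\tau\,dy^2\big).
\]
\end{enumerate}
All metrics in \textup{(d)} have degree of mobility three and admit the projective field $2x\pa_x+y\pa_y$.
\end{proposition}

To extract this from the references, choose a connected open set on which the dimension of the projective algebra is maximal. By unique continuation, the given field is not homothetic on any open subset. If the dimension is at least two, apply \cite[Theorem~1]{BMM}, which is restated with the vector fields in \cite[Theorem~1 and Remark~1]{MMS}. Its form 1a has only homothetic projective fields, and 1b, 1c give (b). The forms 2a--2c give (c), with $w=e^x$ or $w=1/x$. If the dimension is one, \cite[Theorems~1, 2 and Proposition~4]{MV20} (arXiv numbering) place $g$ in the projective class of $(x+y^2)\,dx\,dy$, which is (d).

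\subsection{The complete surfaces}

\begin{proposition}\label{prop:surf}
A complete, simply connected surface with $\dim\sol\ge3$ and a non-affine projective field $v$ appears in Theorem~\ref{thm:global}. The surfaces \textup{(10)--(13)} are complete and carry non-affine projective fields.
\end{proposition}
\begin{proof}
The metrics (10)--(13) are analytic and complete. For (10), the integral $\int_0^1dr/f$ diverges. For (11) and (12), the logarithms of the coordinates that are required to be positive are Lipschitz; for (12) this uses $a^2x^{-2}+b^2y^{-2}\ge(a+b)^2$. For (13), $g\ge dx^2/x^2+dy^2$.

By Lemma~\ref{la:an} and (F2), it suffices to identify an open subset of $M$ with an open subset of a complete analytic model. Also by (F2), $M$ shares no open subset with a connected analytic surface whose curvature is unbounded along a curve of finite length. We go through Proposition~\ref{prop:known}. Case (a) gives item (1) or (2).

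\emph{Case \textup{(b)}.} Put $q=-\varepsilon e^{-bx}$ or $\lambda=1/x$. The metrics become \eqref{eq:q} with $m=1$, $\alpha=1+2/b$, and \eqref{eq:lam} with $m=1$, $\delta=0$. Their non-Killing projective fields are multiples of the glued fields. So $\lie_vL-L^2$ is a linear combination of $\Id$ and $L$ on an open set, hence on $M$. Proposition~\ref{prop:complete} applies.

\emph{Case \textup{(c)}.} Extend $w$ to a component $I$ of $\{w>0,\ R\ne0\}$. The end $w=0$ is at finite distance, and the curvature grows like $w^{-3}$ there. So the left endpoint of $I$ is a positive root of $R$.

If $I=(w_0,w_1)$ is bounded, put $w=w_0\sin^2\theta+w_1\cos^2\theta$ and rescale $y$. The metric becomes a multiple of $(w_0\cos^{-2}\theta+w_1\sin^{-2}\theta)(d\theta^2+dy^2)$, which is item (4) in logarithmic polar coordinates. Otherwise scale so that $I=(1,\infty)$. If $\deg R=1$, then $q=1/w$ gives item (6) with $\alpha=3$. If $\deg R=2$, we may take $R=(w-1)(w-a)$ with $0\ne a\le1$, and $w=r^{-2}$ gives item (10).

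By Clairaut's relation, the non-radial geodesics of (10) are arcs of the curves $r^{-2}=c_0+c_1\cos2\theta+c_2\sin2\theta$ with $c_0^2-c_1^2-c_2^2=a$. These are the centred conics of determinant $a$. So $x\pa_x-y\pa_y$ is projective, as is also noted in \cite{MMS}. It is not homothetic at the origin. It is therefore not affine, because affine fields on non-flat surfaces are homothetic.

\emph{Case \textup{(d)}.} If $K_3=0$, then $\pa_x$ is null. So we may take $K_3=1$. Put
\[
\eta=4y,\qquad \xi=4y^2-12x,\qquad B=K_2,\qquad C=-2K_1 .
\]
The projective field is $\eta\pa_\eta+2\xi\pa_\xi$. By substitution, in the coordinates $(\eta,\xi)$ the metric is a multiple of
\[
g_{B,C}=\frac{U}{D}\,\sigma^{-1},\qquad \sigma=\begin{pmatrix}U&B\eta+C-\eta\xi\\ B\eta+C-\eta\xi&B\xi+C\eta-\xi^2\end{pmatrix},
\]
where $U=\xi-\eta^2$ and $D=\det\sigma$. Let $\eta_1,\eta_2,\eta_3$ be the roots of $t^3-Bt-C$. Then
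\[
D=-\ell_1\ell_2\ell_3,\qquad \ell_k=\xi-(\eta_i+\eta_j)\eta+\eta_i\eta_j,\qquad \{i,j,k\}=\{1,2,3\}.
\]
The metric is definite and analytic on each component of $\{D>0\}$, and our open set may be taken in one of them.

Let $\Omega$ be the component on which $\ell_k<0$ for every real $\eta_k$. The map $\varphi_s(\eta,\xi)=(s\eta,s^2\xi)$ satisfies
\[
\varphi_s^*g_{B,C}=s^{-4}g_{B/s^2,\,C/s^3}.
\]
Since $g_{0,0}$ has degree of mobility three, its curvature is non-zero at some point $p$ with $\xi<0$. For large $s$, the curve $\varphi_s(p)$ lies in $\Omega$ and has finite length, and the curvature grows like $s^4$ along it. This excludes $\Omega$. If there is a non-real or a triple root, then $\{D>0\}=\Omega$. Two possibilities remain.

\smallskip\noindent$\bullet$ \emph{Three distinct real roots.} Use the barycentric coordinates $t_k=\ell_k/((\eta_k-\eta_i)(\eta_k-\eta_j))$, for which $\sum t_k=1$, $\eta=\sum\eta_kt_k$ and $\xi=\sum\eta_k^2t_k$. Then $\sigma$ is the covariance matrix of the points $(\eta_k,\eta_k^2)$ with weights $t_k$. Hence $\sigma^{-1}=\sum dt_k^2/t_k$ and $U=\sum a_k^2t_it_j$, where $a_k=|\eta_i-\eta_j|$. So $g$ is a multiple of
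\[
\Big(\sum_k\frac{a_k^2}{t_k}\Big)\Big(\sum_k\frac{dt_k^2}{t_k}\Big).
\]
The components of $\{D>0\}$ are the triangle $t_1,t_2,t_3>0$ and the three sectors in which exactly one $t_k$ is positive. The sector of the middle root is $\Omega$. On the triangle, $t=(x^2,y^2,z^2)$ with $(x,y,z)\in S^2$ gives item (11). On the sector of an extreme root $\eta_3$, we have $a_3=|a_1-a_2|$, and $t=(-x^2,-y^2,1)/z^2$ gives the half $z>0$ of item (12). All the stated values of $a,b$ arise.

\smallskip\noindent$\bullet$ \emph{A double root.} Applying $\varphi_s$, possibly with $s<0$, we may take the roots to be $1,1,-2$. The only component other than $\Omega$ is $\ell_3<0<\ell_1$. Put $\ell_1=9/y^2$ and $\ell_3=-9x^2/y^2$ with $x,y>0$. Then
\[
\sigma^{-1}=-4\,\frac{dx^2+dy^2}{y^2},\qquad U=-9\,\frac{x^2y^2+(1+x^2)^2}{y^4},\qquad D=729\,\frac{x^2}{y^6}.
\]
This gives the half $y>0$ of item (13).

\smallskip
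It remains to extend $\eta\pa_\eta+2\xi\pa_\xi$ to the whole of (12) and (13). Both substitutions define maps into the projective closure of the $(\eta,\xi)$-plane. They are local diffeomorphisms except for a fold over the line at infinity. Our field is linear, so it extends to the projective plane and is tangent to that line. It therefore lifts smoothly. It is not homothetic, as $(B,C)\ne(0,0)$, and so it is not affine.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $n\ge3$ and apply Proposition~\ref{prop:red}. A field with $\nabla E=\Id$ is properly homothetic, so in that case $M$ is Euclidean by (F1). Otherwise Proposition~\ref{prop:complete} applies. For $n=2$, use Proposition~\ref{prop:complete} if $\dim\sol=2$, and Proposition~\ref{prop:surf} if $\dim\sol\ge3$. The converse is classical for item (1), and is contained in these two propositions for the other items.
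\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Proposition~\ref{prop:red}. If there is a non-affine Riccati field, Proposition~\ref{prop:local} gives a gluing near every point. Not all blocks have type (C), since $m\ge1$.

Otherwise, locally $g=ds^2+g'$, and we may take $s=g(E,\pa_s)$. Then $E'=E-s\pa_s$ is a field on the second factor with $\nabla E'=\Id$. Near a point where $E'\ne0$, this means $g'=dr^2+r^2h$ with $r=|E'|$. Near a zero of $E'$, the metric $g'$ is flat by (F1), and polar coordinates about another centre give the same form.

For the converse in case (i), use Proposition~\ref{prop:local} and note that $\tr L$ is not constant. In case (ii), let $E=s\pa_s+r\pa_r$ and $L=\pa_s\otimes E^\flat+E\otimes ds$. Then $L$ satisfies \eqref{eq:sin} with $\Lambda=\pa_s\neq0$, and $\lie_{sE}\,g=g(L+\tr L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vol}]
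The manifold is not Euclidean space, so by Proposition~\ref{prop:red} and (F1) it carries a non-affine Riccati field. Suppose the universal cover is not a sphere. By Proposition~\ref{prop:complete}, some $\lambda_i$ occupies an unbounded interval. Move a small piece of a level set of $\lambda_i$ in $M^\circ$ towards $|\lambda_i|=\infty$ by the flow of $\pa_i$. It sweeps out a region of $M$ injectively. Since $F(t)\sim|t|^{m+1}$ at infinity, \eqref{eq:lam} shows that the volume density along the flow is comparable to
\[
|\lambda_i|^{(m-1)+(n-m)/2-(m+1)/2}=|\lambda_i|^{(n-3)/2}.
\]
So the volume is infinite, a contradiction.
\end{proof}

\end{document}
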